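\documentclass[12pt]{article}

\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\mult}{mult}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathrm L}
\newcommand{\cL}{\mathcal L}
\newcommand{\inv}{^{-1}}
\newcommand{\sd}{\bigtriangleup}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{df}[thm]{Definition}
\newtheorem*{rmq}{Remark}

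\title{On amenable groups which are superrigid for quantitative orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By the Ornstein--Weiss theorem, orbit equivalence remembers nothing about a free ergodic action of an infinite amenable group. We show that an arbitrarily weak moment condition on the cocycles can force it to remember everything. For every unbounded non-decreasing function $\varphi$, we construct an infinite finitely generated amenable group $\Gamma$ such that any two $\varphi$-integrably orbit equivalent free actions of $\Gamma$ are conjugate. Moreover, every group which is $\varphi$-integrably measure equivalent to $\Gamma$ maps with finite kernel onto a finite index subgroup of $\Gamma$.

In particular, there is a solvable group which has these properties for $\LL^p$ orbit equivalence, for all $p>0$ at once. Its free ergodic actions are classified up to conjugacy by their $\LL^1$ full groups. The main tool is a spectral gap argument which works inside amenable groups.
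\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Belinskaya's theorem and amenable groups}

Two classical results describe opposite ends of the theory of orbit equivalence. On the one hand, Dye \cite{Dye} and Ornstein and Weiss \cite{OW} proved that all free ergodic probability measure-preserving actions of all countably infinite amenable groups are orbit equivalent. On the other hand, Belinskaya \cite{Bel} proved that two ergodic transformations which are orbit equivalent through an \textit{integrable} cocycle are flip-conjugate. Le Ma\^itre \cite{LM} turned the second result into an algebraic classification. He attached to every action of a finitely generated group a Polish group, its $\LL^1$ full group, and showed that for ergodic $\Z$-actions this group is a complete invariant of flip conjugacy.

Quantitative orbit equivalence studies what lies between these two results. We use the following definition from \cite{DKLMT}. All actions in this introduction preserve a probability measure, and $\abs{\,\cdot\,}$ denotes word length.

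\begin{df}\label{df:phi}
Let $\varphi:\R_+\to\R_+$ be non-decreasing and unbounded, and let $\Gamma$ and $\Lambda$ be finitely generated groups. A cocycle $c:\Gamma\times X\to\Lambda$ is \textbf{$\varphi$-integrable} if for every $\gamma\in\Gamma$ there is $C>0$ such that
$$\int_X\varphi\big(\abs{c(\gamma,x)}/C\big)\,d\mu(x)<+\infty.$$
Two free actions are \textbf{$\varphi$-integrably orbit equivalent} if there is an orbit equivalence between them whose two cocycles are $\varphi$-integrable. For $\varphi(t)=t^p$ we speak of \textbf{$\LL^p$ orbit equivalence}.
\end{df}

Several invariants survive in this setting. For amenable groups, $\LL^1$ orbit equivalence preserves entropy \cite{AusEnt}, volume growth \cite[Appendix]{AusNil}, the isoperimetric profile \cite{DKLMT} and, among nilpotent groups, the asymptotic cone \cite{AusNil}. However, Belinskaya's theorem itself has looked like an accident of the group $\Z$ and of the exponent $p=1$.

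Indeed, it fails for $\Z^2$, even for bounded cocycles \cite{FF}. It fails for $\Z$ as soon as $\varphi$ is sublinear \cite{CJLMT}, and in this range all rank one transformations become equivalent \cite{CP}. The acting group is not remembered either. Nilpotent groups with the same Carnot group are $\LL^1$ orbit equivalent, and those with the same growth degree are $\LL^p$ orbit equivalent for all $p<1$ \cite{DLT}. Lamplighter groups are $\LL^1$ orbit equivalent to solvable Baumslag--Solitar groups \cite{DKLMT}, and many couplings between wreath products and related groups are built in \cite{DKLMT,CD}.

\subsection{Superrigid amenable groups}

Groups whose orbit equivalences or measure equivalences all have an algebraic origin have been found among higher rank lattices \cite{Fur}, products of negatively curved groups \cite{MS} and mapping class groups \cite{Kida}. Under an $\LL^1$ assumption one can add hyperbolic lattices \cite{BFS}. Non-amenability is essential in all these works. Our main result says that the strongest form of this phenomenon, which Kida discovered for mapping class groups, also occurs for amenable groups. Any prescribed amount of integrability is enough.

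\begin{thm}[see Sec. \ref{sec:proofs}]\label{thm:main}
Let $\varphi:\R_+\to\R_+$ be non-decreasing and unbounded. There is an infinite finitely generated amenable group $\Gamma$ with the following properties.
\begin{enumerate}[(1)]
\item Any two free actions of $\Gamma$ which are $\varphi$-integrably orbit equivalent are conjugate.
\item If a finitely generated group $\Lambda$ is $\varphi$-integrably measure equivalent to $\Gamma$, then there is a homomorphism $\rho:\Lambda\to\Gamma$ with finite kernel and finite index image.
\item Suppose that a free action $\Gamma\curvearrowright X$ is $\varphi$-integrably orbit equivalent to a free action $\Lambda\curvearrowright Y$ of a finitely generated group. Then for some $\rho$ as above, $\Gamma\curvearrowright X$ is induced from $\rho(\Lambda)\curvearrowright Y/\ker\rho$. If $\Lambda$ has no non-trivial finite normal subgroup, or if all finite index subgroups of $\Gamma$ are ergodic on $X$, then $\rho$ is an isomorphism and the two actions are conjugate through $\rho$.
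\end{enumerate}
One can choose $\Gamma$ so that it contains any given finitely generated amenable group. Alternatively, when $\varphi$ is an iterate of $t\mapsto\log(1+t)$, one can choose $\Gamma$ solvable.
\end{thm}

In (1) there is no mixing or ergodicity assumption, and no automorphism of $\Gamma$ is needed. The order of the quantifiers is optimal, because by the Ornstein--Weiss theorem no group can work for all $\varphi$. The finite kernels and finite index subgroups cannot be avoided either (see Section \ref{sec:optimal}).

The closest earlier result is due to Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLMT}. They deduced from the monotonicity of the isoperimetric profile that, given $\varphi$ and an amenable group $\Lambda$, some amenable group has no $\varphi$-integrable coupling with $\Lambda$. In Theorem \ref{thm:main} a single group is separated from \textit{all} groups which are not virtually isomorphic to it, and each of its free actions is separated from all the others.

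\subsection{Consequences for \texorpdfstring{$\LL^1$}{L1} full groups}

The \textbf{$\LL^1$ full group} of a free action $\Gamma\curvearrowright(X,\mu)$ consists of the invertible transformations $x\mapsto c(x)\cdot x$ where $c:X\to\Gamma$ has integrable word length \cite{LM}. We obtain a solvable group of exponential growth for which the classification theorem of \cite{LM} holds, without the flip and for all exponents.

\begin{cor}\label{cor:L1}
There is a finitely generated solvable group $\Gamma$ of exponential growth such that, for any two free ergodic actions of $\Gamma$, the following are equivalent:
\begin{enumerate}[(1)]
\item the actions are conjugate;
\item their $\LL^1$ full groups are topologically isomorphic;
\item their $\LL^1$ full groups are abstractly isomorphic;
\item the actions are $\LL^p$ orbit equivalent for some $p>0$.
\end{enumerate}
\end{cor}

\subsection{Strategy and outline}

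Our groups are permutational wreath products $\Gamma=(\Z/2\Z)^{(V)}\rtimes Q$. They act on the infinite cube $K=(\Z/2\Z)^{(V)}$, and we show that every self-coupling of $\Gamma$ with a sufficiently small tail comes with an equivariant family of permutations of $K$. We then check that the permutations which arise are elements of $\Gamma$.

This scheme is the one of Kida \cite{Kida}, with $K$ in place of the curve complex. The passage from self-couplings to arbitrary couplings is due to Furman \cite{Fur}. For non-amenable $Q$, wreath products are a well-known source of rigidity \cite{Sako,CPS,IPV,BV}, often through Popa's spectral gap principle \cite{Popa}: a cocycle is controlled on a subgroup as soon as this subgroup commutes with a non-amenable one. On the geometric side, Genevois and Tessera \cite{GT} proved that quasi-isometries of lamplighter groups over one-ended finitely presented groups preserve the cosets of the base.

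The new point is that Popa's principle has a version for amenable groups. An unbounded cocycle on the centralizer of a subgroup $B$ produces almost invariant functions for $B$, which is no contradiction when $B$ is amenable. But we can bound the supports of these functions in terms of $\varphi$ alone, provided the stabilizers of points of $V$ are solvable of bounded derived length. It then suffices to choose $B$ with enormous F\o lner sets. We are left with building a very rigid $Q$-set $V$ with such small stabilizers, and we do this with a family of affine lines over $\Z[1/2]$.

Section \ref{sec:prelim} contains what we need about couplings and isoperimetry. In Section \ref{sec:groups} we define the groups and prove that they are the full automorphism groups of a combinatorial structure. Section \ref{sec:rigid} contains the spectral gap argument and the proofs of the results stated above. We close with some remarks and questions in Section \ref{sec:further}.

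\section{Preliminaries}\label{sec:prelim}

\subsection{Couplings}

All measure spaces are standard and $\sigma$-finite, all maps are measurable, and null sets are neglected.

A \textbf{coupling} of two finitely generated groups $\Gamma$ and $\Lambda$ is a non-null measure space $(\Omega,m)$ with a measure-preserving action of $\Gamma\times\Lambda$ such that each factor acts freely with a fundamental domain of finite measure. Let $X$ be a fundamental domain for $\Lambda$. For $\gamma\in\Gamma$ and $x\in X$ there is a unique $c(\gamma,x)\in\Lambda$ such that
$$\gamma\cdot x:=(\gamma,c(\gamma,x))x\in X.$$
This defines a measure-preserving action of $\Gamma$ on $X\simeq\Omega/\Lambda$ and a cocycle $c$, that is, $c(\gamma\gamma',x)=c(\gamma,\gamma'\cdot x)c(\gamma',x)$. If we identify $X\times\Lambda$ with $\Omega$ via $(x,\lambda)\mapsto\lambda\inv x$, the action of $\Gamma$ on $\Omega$ becomes
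\begin{equation}\label{eq:skew}
\gamma(x,\lambda)=(\gamma\cdot x,c(\gamma,x)\lambda).
\end{equation}
In the same way, a fundamental domain $Y$ for $\Gamma$ yields a cocycle $c':\Lambda\times Y\to\Gamma$.

The coupling is \textbf{$\varphi$-integrable} if $X$ and $Y$ can be chosen so that $c$ and $c'$ are. The groups are then \textbf{$\varphi$-integrably measure equivalent}. When $\Gamma$ and $\Lambda$ act freely on a probability space with the same orbits, the orbit equivalence relation is a coupling. The diagonal is a common fundamental domain, and we recover from it the two actions and the two cocycles of the orbit equivalence.

The \textbf{square} of a coupling $\Omega$ is the quotient $(\Omega\times\Omega)/\Lambda$ by the diagonal action. It is a coupling of $\Gamma$ with itself. The image of $X\times Y$ is a fundamental domain for the second copy of $\Gamma$, and the associated cocycle is
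\begin{equation}\label{eq:square}
(\gamma,(x,y))\mapsto c'(c(\gamma,x),y).
\end{equation}
Symmetrically, $Y\times X$ provides a fundamental domain for the first copy, with the same cocycle.

\subsection{Tame couplings}

The square of a $\varphi$-integrable coupling need not be $\varphi$-integrable, so we work with a tail condition. A \textbf{gauge} is a strictly increasing sequence of integers $(t_n)_{n\geq1}$ such that $t_n\geq4^n$.

\begin{df}
Given a gauge, a coupling is \textbf{tame} if its fundamental domains can be chosen so that for every $\gamma\in\Gamma$,
$$m(\{x\in X:\abs{c(\gamma,x)}>t_n\})=O(4^{-n}),$$
and the same holds for $c'$.
\end{df}

\begin{lem}\label{lem:gauge}
For every non-decreasing unbounded $\varphi$, there is a gauge for which all $\varphi$-integrable couplings and all their squares are tame, whatever the groups and their finite generating sets. If $\varphi$ is an iterated logarithm, we may assume $t_n\leq\exp^{\circ k}(n)$ for some fixed $k$.
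\end{lem}
\begin{proof}
Choose strictly increasing sequences of integers $u_n,v_n\geq4^n$ such that $\varphi(\sqrt{u_n})\geq4^n$ and $\varphi(\sqrt{v_n})\geq4^nu_n$. Put $t_n=u_nv_n$. For an iterated logarithm, this can be done within the required bound.

If $c$ is $\varphi$-integrable, Markov's inequality shows that $\{\abs{c(\gamma,\cdot)}>t\}$ has measure $O(1/\varphi(\sqrt t))$ as $t\to+\infty$. Hence $\{\abs{c(\gamma,\cdot)}>u_n\}$ has measure $O(4^{-n})$. In particular $\varphi$-integrable couplings are tame.

Now let $\lambda\in\Lambda$ have length at most $u_n$. By the cocycle identity,
$$m(\{\abs{c'(\lambda,\cdot)}>u_nv_n\})\leq u_n\max_{\abs s=1}m(\{\abs{c'(s,\cdot)}>v_n\})=O(4^{-n}),$$
uniformly in $\lambda$. By Fubini's theorem, the cocycle \eqref{eq:square} also has the required tail.
\end{proof}

\subsection{Isoperimetry}

Let $B$ be an infinite group with a finite symmetric generating set $S$. Its \textbf{isoperimetric profile} is
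$$j_B(N)=\sup\left\{\frac{\norm f_1}{\sum_{s\in S}\norm{sf-f}_1}\;:\;f:B\to\R,\ 0<\abs{\supp f}\leq N\right\}.$$
It is unbounded exactly when $B$ is amenable. We will use the following two known results.

\begin{thm}\label{thm:profiles}
\begin{enumerate}[(i)]
\item \textup{(Erschler \cite{Ers06}; see also \cite[Thm. 1.1]{BZ})} For every non-decreasing unbounded function $\psi\geq1$, there is an infinite finitely generated amenable group $B$ such that $j_B=O(\psi)$.
\item \textup{(Erschler \cite{Ers03})} Let $B_0=\Z$ and $B_{k+1}=(\Z/2\Z)\wr B_k$. Then $j_{B_k}(N)=O(\log^{\circ k}N)$.
\end{enumerate}
\end{thm}

In the other direction, solvable groups of bounded derived length are uniformly amenable \cite{Kel}. Here is a quantitative version of this fact. For an integer $a\geq1$, put $\kappa_0(a)=1$ and $\kappa_{d+1}(a)=\kappa_d(a)\,a^{a\kappa_d(a)}$.

\begin{lem}\label{lem:solvable}
Let $H$ be a solvable group of derived length at most $d$, and let $T\subseteq H$ have at most $a$ elements. There is a probability measure $\nu$ on $H$, supported on at most $\kappa_d(a)$ points, such that $\norm{t\nu-\nu}_1\leq2d/a$ for all $t\in T$.
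\end{lem}
\begin{proof}
The case $d=0$ is trivial. Suppose $H$ has derived length at most $d+1$, and let $N$ be an abelian normal subgroup such that $H/N$ has derived length at most $d$. Take a measure $\bar\nu$ on $H/N$ given by induction, and a section $\sigma:H/N\to H$.

List the elements $\sigma(ty)\inv t\sigma(y)\in N$, for $t\in T$ and $y\in\supp\bar\nu$, as $h_1,\dots,h_k$, where $k\leq a\kappa_d(a)$. Let $\theta$ be the law of $h_1^{i_1}\cdots h_k^{i_k}$, where the exponents are independent and uniform in $\{1,\dots,a\}$. Then $\norm{h_i\theta-\theta}_1\leq2/a$ for all $i$. Put $\nu=\sum_y\bar\nu(y)\,\sigma(y)\theta$. For $t\in T$, the measure $t\nu$ is within $2/a$ of $\sum_y\bar\nu(y)\,\sigma(ty)\theta$, which is within $\norm{t\bar\nu-\bar\nu}_1$ of $\nu$.
\end{proof}

To a gauge $(t_n)$ we associate the following sequences:
\begin{equation}\label{eq:sequences}
z_n=2^{t_n^3},\quad r_n=4z_{n+1},\quad a_n=2^{r_n^2},\quad L_n=a_n\kappa_4(a_n),\quad N_n=(r_nL_n)^2.
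\end{equation}
What matters is that they do not depend on any group.

\begin{df}
Given a gauge, an infinite finitely generated amenable group $B$ is \textbf{large} if $j_B(N_n)=O(2^n)$.
\end{df}

\begin{lem}\label{lem:large}
For every gauge, every finitely generated amenable group embeds into a large group. If $t_n\leq\exp^{\circ k}(n)$ for some fixed $k$, there is a solvable large group.
\end{lem}
\begin{proof}
A large group $B$ exists by Theorem \ref{thm:profiles}(i). If $B'$ is finitely generated and amenable, then $B\times B'$ is large, as one sees by restricting functions to the cosets of $B$. Under the second assumption $N_n\leq\exp^{\circ l}(n)$ for some fixed $l$, so the group $B_l$ of Theorem \ref{thm:profiles}(ii) is large.
\end{proof}

\section{The groups and their geometry}\label{sec:groups}

In this section $B$ is any infinite finitely generated group. We associate to it a group $\Gamma=\Gamma(B)$.

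\subsection{Definition and first properties}

\paragraph{A graph.} We start with a variant of Frucht's classical construction. Let $s_1,\dots,s_k$ be non-trivial elements generating $B$, where $k\geq2$ and repetitions are allowed. For each $b\in B$ and each $i$, join $b$ to $bs_i$ by a path $b,x,y,z,bs_i$ with three new vertices, and join $x$ to $y$ by a second new path of length $i+2$. Call the resulting graph $\mathcal X$.

This graph is connected, has no triangles, and all its degrees are at least $2$. The group $B$ acts freely on its vertices and on its edges, with finitely many orbits. Moreover $B$ is the whole automorphism group of $\mathcal X$. Indeed, the elements of $B$ are the vertices of degree at least $4$, and each added piece determines its label $i$ and its orientation and has no symmetry. So an automorphism is determined by its restriction to $B$, which commutes with right multiplication by every $s_i$.

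\paragraph{A family of lines.} Let $A=\Z[1/2]$, and let $M$ be the free $A$-module with a basis $(e_u)$ indexed by the vertices of $\mathcal X$. The group
$$G=M\rtimes(A^\times\times B)$$
acts on $M$ by affine maps, where $A^\times=\{\pm2^n:n\in\Z\}$ acts by scalars.

The \textbf{directions} are the vectors $e_u$, and the vectors $e_u-e_v$ where $\{u,v\}$ is an edge, taken up to sign. A \textbf{line} is a set $p+Ad$, where $p\in M$ and $d$ is a direction. We denote by $\cL$ the set of lines. It consists of finitely many $G$-orbits. We record three properties of directions.

\begin{enumerate}[(D1)]
\item If $d\neq d'$ are directions, then they are linearly independent and $(\Q d+\Q d')\cap M=Ad+Ad'$. Indeed their coordinates lie in $\{0,\pm1\}$, and some coordinate vanishes on exactly one of them.
\item Three distinct directions are linearly dependent if and only if they are of the form $e_u,e_v,e_u-e_v$, since $\mathcal X$ has no triangles. In particular a rational plane contains at most three directions.
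\item If one direction is removed, the others still generate $M$.
\end{enumerate}

As $B$ acts freely on the set of directions, an element of $G$ which preserves a line has the form $p\mapsto\lambda p+p_0$ with $\lambda\in A^\times$. So the stabilizer of a line is isomorphic to $A\rtimes A^\times$, and is metabelian.

\paragraph{A cube.} Let
$$Q=(G\times G)\rtimes\Z/2\Z\qquad\text{and}\qquad V=\cL\times\cL,$$
where $\Z/2\Z$ exchanges the two factors. Let $K$ be the group of finite subsets of $V$ under symmetric difference. Our group is
$$\Gamma=K\rtimes Q.$$
It is finitely generated since $Q$ is and $V$ has finitely many $Q$-orbits. It is amenable when $B$ is amenable, and solvable when $B$ is solvable.

The group $\Gamma$ acts on $V$ through $Q$, and we write $\gamma E$ for the image of a set $E\subseteq V$. Note that \textit{the stabilizer in $\Gamma$ of a point of $V$ is solvable of derived length at most $4$}, whatever $B$ is. Let $k(\gamma)\in K$ be the first coordinate of $\gamma$, so that $k(\gamma\gamma')=k(\gamma)\sd\gamma k(\gamma')$. We get a second action on subsets of $V$ by putting
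$$\gamma*E=k(\gamma)\sd\gamma E.$$
We always view $K$ as a $\Gamma$-set through this action. It is transitive, and the stabilizer of $\emptyset$ is $Q$. Since all $Q$-orbits in $V$ are infinite, $\emptyset$ is the only element of $K$ with a finite $Q$-orbit.

\subsection{A reconstruction theorem}

\begin{df}
Let a group $H$ act on a set $Z$, and let $y,y'\in Z$. The \textbf{closure} $\cl(y,y')$ is the set of points of $Z$ which have a finite orbit under the subgroup $\{h\in H:hy=y\text{ and }hy'=y'\}$. A permutation $f$ of $Z$ \textbf{preserves closures} if $f(\cl(y,y'))=\cl(f(y),f(y'))$ for all $y,y'\in Z$.
\end{df}

Elements of $H$ preserve closures. We will prove the converse successively for $G\curvearrowright\cL$, for $Q\curvearrowright V$ and for $\Gamma\curvearrowright K$.

A \textbf{pencil} is either the set of all lines with a given direction, or the set of all lines through a given point of $M$. Two distinct pencils have at most one line in common, and each line belongs to infinitely many pencils.

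\begin{lem}\label{lem:closures}
Let $\ell,\ell'\in\cL$. If $\ell=\ell'$, then $\cl(\ell,\ell')=\{\ell\}$. If they are distinct and lie in a common pencil, then $\cl(\ell,\ell')$ is this pencil. Otherwise $\cl(\ell,\ell')=\cL$.
\end{lem}
\begin{proof}
We may assume $\ell=Ad$. Observe that the lines with a finite orbit under the translations by $Ad$ are those with direction $d$. Also, since the quotient of $M$ by any line through $0$ is torsion-free, the lines with a finite orbit under $A^\times$ are those through $0$. This proves the first assertion.

If $\ell'\neq\ell$ is parallel to $\ell$, their common stabilizer is $Ad$. If $\ell'\neq\ell$ meets $\ell$, say at $0$, it is $A^\times$. This proves the second assertion.

Finally, suppose that $\ell$ and $\ell'$ are disjoint and not parallel, and that both are preserved by $p\mapsto\lambda p+p_0$. If $\lambda\neq1$, the fixed point of this map in $M\otimes\Q$ lies on the two rational lines spanned by $\ell$ and $\ell'$. By (D1) the lines $\ell$ and $\ell'$ then meet, a contradiction. So $\lambda=1$, hence $p_0=0$, and the common stabilizer is trivial.
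\end{proof}

\begin{prop}\label{prop:lines}
Every permutation of $\cL$ which preserves closures is given by an element of $G$.
\end{prop}
\begin{proof}
By the lemma, such a permutation $f$ permutes the pencils. Let us check that it respects their two types. Call two lines adjacent if they lie in a common pencil. Let $\mathcal P$ be a pencil and let $\ell\notin\mathcal P$. If $\mathcal P$ is a class of parallel lines, then $\ell$ is adjacent to infinitely many members of $\mathcal P$. If $\mathcal P$ is the pencil of a point $p$, the members of $\mathcal P$ adjacent to $\ell$ lie in the rational affine plane spanned by $p$ and $\ell$, so there are at most three of them by (D2).

Thus $f$ comes from a permutation of $M$, still denoted by $f$, which maps lines onto lines and induces a permutation of the set of directions. Let $d\neq d'$ be directions, and let $x\in Ad$, $y\in Ad'$ and $p\in M$. Then
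$$f(p+x+y)=f(p+x)+f(p+y)-f(p),$$
because both sides lie on the two non-parallel lines $f(p+x+Ad')$ and $f(p+y+Ad)$. So the map $p\mapsto f(p+x)-f(p)$ is invariant under $Ad'$ for every $d'\neq d$. By (D3) it is constant. It follows that $f_0=f-f(0)$ is additive, hence $A$-linear.

By (D2), a direction $e_u$ belongs to at least two dependent triples, while a direction $e_u-e_v$ belongs to exactly one. So $f_0(e_u)=\lambda_ue_{\p(u)}$, where $\lambda_u\in A^\times$ and $\pi$ is a permutation of the vertices. By (D2) again, $\pi$ is an automorphism of $\mathcal X$, so $\pi\in B$. For every edge $\{u,v\}$, the vector $f_0(e_u-e_v)$ is a multiple of a direction, which forces $\lambda_u=\lambda_v$. As $\mathcal X$ is connected, $f\in G$.
\end{proof}

\begin{prop}\label{prop:product}
Every permutation of $V$ which preserves closures is given by an element of $Q$.
\end{prop}
\begin{proof}
Closures do not change when we replace $Q$ by its finite index subgroup $G\times G$. So the closure of $(\ell_1,\ell_2)$ and $(\ell_1',\ell_2')$ is $\cl(\ell_1,\ell_1')\times\cl(\ell_2,\ell_2')$. Let $\mathcal C$ be the set of closures of pairs of distinct points, ordered by inclusion. It consists of the products $C_1\times C_2$, where each $C_i$ is a singleton, a pencil or $\cL$, and at least one is not a singleton.

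The minimal members of $\mathcal C$ are the products of a singleton and a pencil. If these are removed, the minimal members of what remains are the rows $\cL\times\{\ell\}$, the columns $\{\ell\}\times\cL$, and the products of two pencils. Inside a product of two pencils, each point belongs to exactly two minimal members of $\mathcal C$. Inside a row or a column, it belongs to infinitely many.

Hence a permutation $f$ which preserves closures permutes the set of rows and columns. Two of these are disjoint exactly when they are distinct and of the same type. After composing with the flip if necessary, we thus have $f=f_1\times f_2$. Both $f_1$ and $f_2$ preserve closures, so they belong to $G$ by Proposition \ref{prop:lines}.
\end{proof}

\begin{thm}\label{thm:reconstruction}
The action of $\Gamma$ on $K$ identifies $\Gamma$ with the group of all permutations of $K$ which preserve closures.
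\end{thm}
\begin{proof}
The action is faithful, because $G$ acts faithfully on $\cL$ and hence $Q$ acts faithfully on $V$. A finite subset of $V$ has a finite orbit under a subgroup of $Q$ if and only if all its elements do. So for $u,v\in V$, the set $\cl(\emptyset,\{u,v\})$ consists of the finite subsets of $\cl(u,v)$. Moreover $\cl(\emptyset,E)$ always contains all the subsets of $E$. Since $\cl(u,u)=\{u\}$, we see that $\cl(\emptyset,E)$ has exactly two elements if and only if $\abs E=1$. By transitivity, $\cl(E,E')$ has exactly two elements if and only if $\abs{E\sd E'}=1$.

Let $f$ be a permutation of $K$ which preserves closures. We may assume $f(\emptyset)=\emptyset$. By the above, $f$ is an automorphism of the graph in which $E$ and $E'$ are adjacent when $\abs{E\sd E'}=1$. So $f$ preserves cardinality, and induces a permutation $\pi$ of $V$. A set with $n\geq2$ elements is the union of its neighbours with $n-1$ elements, so $f(E)=\pi(E)$ for all $E$ by induction. The description of $\cl(\emptyset,\{u,v\})$ shows that $\pi$ preserves closures, and we conclude by Proposition \ref{prop:product}.
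\end{proof}

\section{Superrigidity}\label{sec:rigid}

We now fix a gauge and a large group $B$, and we let $\Gamma=\Gamma(B)$. Our goal is the following result.

\begin{thm}\label{thm:taut}
Let $\Omega$ be a tame coupling of $\Gamma$ with itself. There is a unique map $\Phi:\Omega\to\Gamma$ such that for all $\gamma,\gamma'\in\Gamma$,
$$\Phi((\gamma,\gamma')\omega)=\gamma'\,\Phi(\omega)\,\gamma\inv.$$
\end{thm}

Until the end of Section \ref{sec:self}, $\Omega$ is such a coupling. We let $X$ be a fundamental domain for the second copy of $\Gamma$ whose cocycle $c:\Gamma\times X\to\Gamma$ witnesses tameness. We normalize $m$ so that its restriction $\mu$ to $X$ is a probability measure. The letter $C$ denotes constants which may depend on $\Gamma$ and on the coupling, and which may change from line to line.

Fix a set $V_0$ of representatives for the $Q$-orbits in $V$. We endow $\Gamma$ with the word length associated with a finite symmetric generating set of $Q$ together with the singletons $\{v\}$ for $v\in V_0$. For $v\in V$, put $\abs v=\min\{\abs\gamma:v\in\gamma V_0\}$. Then $\abs{\abs{\gamma v}-\abs v}\leq\abs\gamma$, and at most $C^{r+1}$ points satisfy $\abs v\leq r$. Writing $\gamma$ as a product of generators, we also see that
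\begin{equation}\label{eq:local}
k(\gamma)\text{ has at most }\abs\gamma\text{ elements, and each of them satisfies }\abs v\leq\abs\gamma.
\end{equation}

\subsection{A Poincar\'e inequality}

Let $P$ be one of the two subgroups $B\times1$ and $1\times B$ of $G\times G\leq\Gamma$, and let $S$ be a finite symmetric generating set of $P$. The group $\Gamma$ acts on $X\times V$ by $\gamma(x,v)=(\gamma\cdot x,c(\gamma,x)v)$, preserving the product of $\mu$ and the counting measure. For $f\in\LL^1(X\times V)$, we put
$$\bar f(x)=\sum_{v\in V}f(x,v)\qquad\text{and}\qquad\norm{\nabla f}=\sum_{s\in S}\norm{f\circ s-f}_1.$$
We use the same notation $\norm{\nabla\,\cdot\,}$ for functions on $\Omega$, on which $P$ acts as a subgroup of the first copy of $\Gamma$.

The \textbf{multiplicity} of $x\in X$ is $\mult(x)=\abs{\{\gamma\in\Gamma:c(\gamma,x)=1\}}$. It is the number of points of $X$ in the orbit of $x\in\Omega$ under the first copy of $\Gamma$. Since this copy has a fundamental domain and $m(X)<+\infty$, it is almost surely finite. For an orbit equivalence it equals $1$.

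\begin{prop}\label{prop:poincare}
For all sufficiently large $n$, the following holds. Let $f:X\times V\to[0,1]$ satisfy $\bar f\leq1$, and suppose that $f(x,v)=0$ whenever $\abs v>r_n$. Then
$$\int_X\bar f\,d\mu\leq C2^n\left(\norm{\nabla f}+4^{-n}\right)+\int_{\{\mult>r_n\}}\bar f\,d\mu.$$
\end{prop}
\begin{proof}
We will lift $f$ to a function on $\Omega$ with small support. For large $n$, the ball of radius $3r_n$ in $\Gamma$ and the set $\{v:\abs v\leq r_n\}$ both have at most $a_n$ elements. For each $v_0\in V_0$, apply Lemma \ref{lem:solvable} with $d=4$ and $a=a_n$ to the stabilizer of $v_0$ in $\Gamma$ and to the set of its elements of length at most $3r_n$. Call the resulting measure $\nu_{v_0}$.

Write each $v\in V$ as $v=\gamma_vv_0$, where $v_0\in V_0$ and $\abs{\gamma_v}=\abs v$, and put $\xi_v=\gamma_v\nu_{v_0}$. If $\abs v$, $\abs{\gamma v}$ and $\abs\gamma$ are all at most $r_n$, then $\gamma_{\gamma v}\inv\gamma\gamma_v$ fixes $v_0$ and has length at most $3r_n$. Therefore
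\begin{equation}\label{eq:xi}
\norm{\gamma\xi_v-\xi_{\gamma v}}_1\leq8/a_n.
\end{equation}

Identify $\Omega$ with $X\times\Gamma$ as in \eqref{eq:skew}, and define
$$F(x,\lambda)=\sum_{v\in V}f(x,v)\,\xi_v(\lambda).$$
Then $0\leq F\leq1$ and $\sum_\lambda F(x,\lambda)=\bar f(x)$. Moreover $F$ is supported in $X\times L$ for some $L\subseteq\Gamma$ of cardinality $L_n$. For $s\in S$ and $x\in X$, writing $\gamma=c(s,x)$, we have
\begin{align*}
\sum_\lambda\abs{F(s\cdot x,\gamma\lambda)-F(x,\lambda)}\leq{}&\sum_v\abs{f(s\cdot x,\gamma v)-f(x,v)}\\
&+\sum_v\min\big(f(s\cdot x,\gamma v),f(x,v)\big)\norm{\gamma\xi_v-\xi_{\gamma v}}_1.
\end{align*}
The last sum is at most $8/a_n$ when $\abs\gamma\leq r_n$ by \eqref{eq:xi}, and it is always at most $2$. Since $r_n\geq t_n$, tameness gives
\begin{equation}\label{eq:gradF}
\norm{\nabla F}\leq\norm{\nabla f}+C4^{-n}.
\end{equation}

Let $Y$ be a fundamental domain for the first copy of $\Gamma$. For $y\in Y$ and $\lambda\in\Gamma$, let $\iota_\lambda(y)$ be the number of points of $X\times\{\lambda\}$ in the orbit of $y$ under this copy. Then $\int_Y\iota_\lambda\,dm=1$, and $\iota_\lambda(y)=\mult(x)$ whenever $(x,\lambda)$ is in the orbit of $y$. Say that $y$ and its orbit are \textit{bad} if $\sum_{\lambda\in L}\iota_\lambda(y)>N_n$. By Markov's inequality, the set of bad points of $Y$ has measure at most $L_n/N_n$. So the integral of $F$ over the bad orbits is at most
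$$\int_{\{\mult>r_n\}}\bar f\,d\mu+r_nL_n\cdot\frac{L_n}{N_n}=\int_{\{\mult>r_n\}}\bar f\,d\mu+\frac1{r_n}.$$

The remaining orbits split into free $P$-orbits, on each of which $F$ is supported on at most $N_n$ points. By the definition of the isoperimetric profile, the integral of $F$ over these orbits is at most $j_B(N_n)\norm{\nabla F}$. We conclude using \eqref{eq:gradF}, the largeness of $B$, and the inequality $1/r_n\leq2^{-n}$.
\end{proof}

In what follows, $\theta_n:\R_+\to[0,1]$ is the function which equals $1$ on $[0,r_n/2]$, vanishes on $[r_n,+\infty)$ and is affine in between. Note that $\abs{\theta_n(\abs{\gamma v})-\theta_n(\abs v)}\leq4^{-n}$ whenever $\abs\gamma\leq t_n$.

\begin{cor}\label{cor:nowall}
Let $x\mapsto W(x)$ be a map from $X$ to the finite subsets of $V$ such that $W(s\cdot x)=c(s,x)W(x)$ for all $s\in P$. Then $W(x)=\emptyset$ almost surely.
\end{cor}
\begin{proof}
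Put $f_n(x,v)=\theta_n(\abs v)/\abs{W(x)}$ if $v\in W(x)$, and $f_n(x,v)=0$ otherwise. By tameness $\norm{\nabla f_n}\leq C4^{-n}$, so $\int\bar f_n\,d\mu\to0$ by the proposition. On the other hand, $\bar f_n$ converges pointwise to the indicator function of $\{W\neq\emptyset\}$.
\end{proof}

\subsection{Spectral gap and fixed points}

We now come to the main step. It says that the cocycle is bounded in measure on the centralizer of $P$, as far as the action on $K$ is concerned.

\begin{prop}\label{prop:gap}
For every $\epsilon>0$ there is $R>0$ such that for every $g\in\Gamma$ which centralizes $P$,
$$\mu\left(\left\{x\in X:\text{the set }k(c(g,x)\inv)\text{ has more than }R\text{ elements}\right\}\right)<\epsilon.$$
\end{prop}
\begin{proof}
Fix such a $g$. None of the constants below will depend on $g$, and neither will the meaning of ``large $n$''. Put
$$W(x)=k(c(g,x)\inv)\qquad\text{and}\qquad\delta(x,v)=\min\big(\abs v,\abs{c(g,x)v}\big).$$
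Thus $\delta(x,v)$ measures how far $v$ is from the two ends of the displacement $c(g,x)$. Let $w(x,v)=\delta(x,v)$ if $v\in W(x)$ and $w(x,v)=0$ otherwise, and let $Z(x)=\sum_vw(x,v)$. Since $\abs{W(x)}\leq Z(x)+2\abs{V_0}$, it suffices to bound the tail of $Z$ uniformly in $g$.

For $s\in S$, say that the pair $(s,x)$ is \textit{$n$-short} if both $c(s,x)$ and $c(s,g\cdot x)$ have length at most $t_n$. By tameness, this fails for a set of $x$ of measure at most $C4^{-n}$.

\begin{claim}
If $n$ is large, $(s,x)$ is $n$-short and $Z(x)\geq z_n/2$, then
$$\sum_{v\in V}\abs{w(s\cdot x,c(s,x)v)-w(x,v)}\leq\frac2{t_n}Z(x).$$
\end{claim}

To prove the claim, write $\gamma_1=c(s,x)$, $\gamma_2=c(s,g\cdot x)$ and $\eta=c(g,x)$. Since $g$ and $s$ commute, $c(g,s\cdot x)=\gamma_2\eta\gamma_1\inv$. Hence
$$\delta(x,v)=\min(\abs v,\abs{\eta v}),\qquad\delta(s\cdot x,\gamma_1v)=\min(\abs{\gamma_1v},\abs{\gamma_2\eta v}),$$
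and these two numbers differ by at most $t_n$. Expanding $W(s\cdot x)=k(\gamma_1\eta\inv\gamma_2\inv)$ and using $\gamma\inv k(\gamma)=k(\gamma\inv)$, we obtain
$$\gamma_1\inv W(s\cdot x)\sd W(x)=k(\gamma_1\inv)\sd\eta\inv k(\gamma_2\inv).$$
By \eqref{eq:local} this set has at most $2t_n$ elements. If $v\in k(\gamma_1\inv)$, then $\gamma_1v\in k(\gamma_1)$, so $\abs v$ and $\abs{\gamma_1v}$ are at most $t_n$. If $\eta v\in k(\gamma_2\inv)$, then $\abs{\eta v}$ and $\abs{\gamma_2\eta v}$ are at most $t_n$ for the same reason. In both cases $\delta(x,v)$ and $\delta(s\cdot x,\gamma_1v)$ are at most $t_n$.

So every term of the sum in the claim is at most $t_n$, and at most $\abs{W(x)}+2t_n$ of them are non-zero. By separating the points with $\delta(x,v)\leq t_n^2$ from the others, we get
$$\abs{W(x)}\leq C^{t_n^2}+Z(x)/t_n^2.$$
Since $Z(x)\geq2^{t_n^3-1}$, we have $C^{t_n^2}+2t_n\leq Z(x)/t_n^2$ for large $n$. The claim follows.\\

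We now treat each range of values of $Z$ separately. Let $\chi_n:\R_+\to[0,1]$ equal $1$ on $[z_n,z_{n+1}]$, vanish outside $(z_n/2,2z_{n+1})$, and be $1$-Lipschitz as a function of $\log_2$ of its argument. As $z_{n+1}\geq4z_n$, we have $\sum_n\chi_n\leq2$. Define
$$f_n(x,v)=\chi_n(Z(x))\,\frac{w(x,v)}{Z(x)},$$
with $f_n(x,v)=0$ when $Z(x)=0$. Then $\bar f_n=\chi_n\circ Z$.

Let $n$ be large and let $(s,x)$ be $n$-short. We check that
\begin{equation}\label{eq:variation}
\sum_{v\in V}\abs{f_n(s\cdot x,c(s,x)v)-f_n(x,v)}\leq C/t_n.
\end{equation}
If $Z(x)$ and $Z(s\cdot x)$ are both smaller than $z_n/2$, the sum vanishes. Otherwise, after replacing $(s,x)$ by the $n$-short pair $(s\inv,s\cdot x)$ if necessary, we may apply the claim. It shows that $Z(s\cdot x)/Z(x)$ is within $2/t_n$ of $1$, and that the probability vectors $w(s\cdot x,c(s,x)\,\cdot\,)/Z(s\cdot x)$ and $w(x,\cdot)/Z(x)$ are at $\ell^1$ distance at most $4/t_n$. This gives \eqref{eq:variation}.

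If $f_n(x,v)\neq0$, then $\delta(x,v)\leq Z(x)\leq2z_{n+1}=r_n/2$. Hence $f_n\leq f_n'+f_n''$, where
$$f_n'(x,v)=f_n(x,v)\,\theta_n(\abs v)\qquad\text{and}\qquad f_n''(x,v)=f_n(x,v)\,\theta_n(\abs{c(g,x)v}).$$
On $n$-short pairs the two cut-off factors vary by at most $4^{-n}$. So \eqref{eq:variation}, the inequality $t_n\geq4^n$ and tameness show that $\norm{\nabla f_n'}$ and $\norm{\nabla f_n''}$ are at most $C4^{-n}$.

Proposition \ref{prop:poincare} applies to $f_n'$. It also applies to $f_n''\circ g\inv$, which vanishes when $\abs v>r_n$ and has the same gradient norm as $f_n''$ because $g$ commutes with $P$. Adding the two inequalities, we obtain
$$\int_X\chi_n\circ Z\,d\mu\leq C2^{-n}+\int_X\chi_n(Z(x))\left(\mathbf 1_{\mult(x)>r_n}+\mathbf 1_{\mult(g\cdot x)>r_n}\right)d\mu(x).$$
Summing over $n\geq n_0$, we conclude that for large $n_0$,
$$\mu(\{Z\geq z_{n_0}\})\leq C2^{-n_0}+4\mu(\{\mult>r_{n_0}\}).$$
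The right-hand side does not depend on $g$ and tends to zero.
\end{proof}

For a subgroup $H\leq\Gamma$, say that a map $\sigma:X\to K$ is \textbf{$H$-equivariant} if $\sigma(h\cdot x)=c(h,x)*\sigma(x)$ for all $h\in H$.

\begin{thm}\label{thm:fixed}
There is a unique $Q$-equivariant map $\sigma:X\to K$.
\end{thm}
\begin{proof}
If $\sigma$ and $\sigma'$ are both $(1\times B)$-equivariant, then Corollary \ref{cor:nowall} applies to $W=\sigma\sd\sigma'$, so $\sigma=\sigma'$. In particular uniqueness holds.

Let $H=1\times G$. This group is amenable and centralizes $B\times1$. Take a right F\o lner sequence $(F_i)$ in $H$, and consider the probability measures
$$\nu_i^x=\frac1{\abs{F_i}}\sum_{g\in F_i}\delta_{c(g,x)\inv*\emptyset}$$
on the compact space $2^V$ of all subsets of $V$. For $h\in H$, the image of $\nu_i^{h\cdot x}$ under $c(h,x)\inv$ is given by the same formula with $F_ih$ in place of $F_i$. So a weak-$*$ limit point of the sequence $(\nu_i)$ in the dual of $\LL^1(X,C(2^V))$ is a field of probability measures $(\nu^x)$ such that $\nu^{h\cdot x}$ is the image of $\nu^x$ under $c(h,x)$ for all $h\in H$.

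The set $\{E:\abs E\leq R\}$ is closed in $2^V$. By Proposition \ref{prop:gap}, its measure for $\int_X\nu_i^x\,d\mu(x)$ tends to $1$ as $R\to+\infty$, uniformly in $i$. Hence almost every $\nu^x$ is carried by the countable set $K$.

Let $\mathcal F(x)\subseteq K$ be the non-empty finite set of atoms of $\nu^x$ of maximal mass. Corollary \ref{cor:nowall}, with $P=1\times B$, applies to
$$W(x)=\bigcup_{E,E'\in\mathcal F(x)}E\sd E'.$$
So $\mathcal F(x)$ is a singleton $\{\sigma(x)\}$, and $\sigma$ is $H$-equivariant.

Finally, if $\sigma$ is equivariant for a subgroup and $q$ normalizes this subgroup, then so is the map $x\mapsto c(q,x)\inv*\sigma(q\cdot x)$. When the subgroup contains $1\times B$, the first paragraph shows that this map equals $\sigma$. As $H$ is normal in $G\times G$, which is normal in $Q$, two applications of this remark show that $\sigma$ is $Q$-equivariant.
\end{proof}

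\subsection{Self-couplings}\label{sec:self}

\begin{proof}[Proof of Theorem \ref{thm:taut}]
Consider families of maps $\Phi_\omega:K\to K$, indexed by $\omega\in\Omega$, such that
\begin{equation}\label{eq:family}
\Phi_{(\gamma,\gamma')\omega}(\gamma*E)=\gamma'*\Phi_\omega(E).
\end{equation}
Such a family is determined by the map $x\mapsto\Phi_x(\emptyset)$ on $X$, which is $Q$-equivariant. Conversely, a $Q$-equivariant map $\sigma$ extends to $\Omega$ by $\sigma((1,\gamma')x)=\gamma'*\sigma(x)$. The extension is $(Q\times1)$-invariant, and the formula $\Phi_\omega(\gamma*\emptyset)=\sigma((\gamma\inv,1)\omega)$ defines a family satisfying \eqref{eq:family}. So by Theorem \ref{thm:fixed} there is exactly one such family. In view of Theorem \ref{thm:reconstruction}, it remains to show that almost every $\Phi_\omega$ is a permutation which preserves closures.\\

Exchanging the two copies of $\Gamma$, we get a family $\Psi_\omega$ such that $\Psi_{(\gamma,\gamma')\omega}(\gamma'*E)=\gamma*\Psi_\omega(E)$. The composition $\Theta_\omega=\Psi_\omega\circ\Phi_\omega$ is invariant under the second copy of $\Gamma$, and satisfies $\Theta_{\gamma\cdot x}(\gamma*E)=\gamma*\Theta_x(E)$ on $X$. So the law of $\Theta_x(\emptyset)$ is a $Q$-invariant probability measure on $K$. It is carried by finite $Q$-orbits, hence $\Theta_x(\emptyset)=\emptyset$ almost surely. By transitivity $\Theta_\omega$ is the identity. By symmetry, $\Phi_\omega$ is a permutation with inverse $\Psi_\omega$.\\

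Now fix $E_1,E_2,E_1',E_2'\in K$ and $E\in\cl(E_1,E_2)$. Let $H$ and $H'$ be the stabilizers in $\Gamma$ of the ordered pairs $(E_1,E_2)$ and $(E_1',E_2')$. The stabilizer $H_0$ of $E$ in $H$ has finite index. The set
$$\Omega'=\{\omega\in\Omega:\Phi_\omega(E_1)=E_1'\text{ and }\Phi_\omega(E_2)=E_2'\}$$
is $(H\times H')$-invariant. If $\omega$ and $(\gamma,1)\omega$ both belong to $\Omega'$, then $\gamma\in H$ because $\Phi_\omega$ is injective. So $\Omega'/(H\times1)$ embeds into $\Omega/(\Gamma\times1)$ and has finite measure. The same is then true of $\Omega'/(H_0\times1)$.

On this last space, $\omega\mapsto\Phi_\omega(E)$ is well defined and commutes with the actions of $H'$. It pushes the measure forward to a finite $H'$-invariant measure on $K$, which is carried by finite $H'$-orbits. So $\Phi_\omega(E)\in\cl(E_1',E_2')$ for almost all $\omega\in\Omega'$.

As $K$ is countable, we conclude that almost surely
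$$\Phi_\omega(\cl(E_1,E_2))\subseteq\cl(\Phi_\omega(E_1),\Phi_\omega(E_2))$$
for all $E_1,E_2\in K$. The same argument applied to $\Psi_\omega$ gives the reverse inclusion.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

The next step is Furman's argument \cite{Fur}, in a form close to \cite{BFS}. We give the details in order to keep track of tameness.

\begin{prop}\label{prop:furman}
Let $\Omega$ be a coupling of $\Gamma$ with a finitely generated group $\Lambda$, such that the cocycle \eqref{eq:square} of its square satisfies the tail condition defining tameness. There are a homomorphism $\rho:\Lambda\to\Gamma$ and a map $\Phi:\Omega\to\Gamma$ such that
$$\Phi((\gamma,\lambda)\omega)=\gamma\,\Phi(\omega)\,\rho(\lambda)\inv.$$
Moreover, if $X$ and $Y$ are fundamental domains for $\Lambda$ and $\Gamma$ respectively, then $\ker\rho$ is finite and
\begin{equation}\label{eq:index}
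\frac{[\Gamma:\rho(\Lambda)]}{\abs{\ker\rho}}=\frac{m(X)}{m(Y)}.
\end{equation}
\end{prop}
\begin{proof}
Theorem \ref{thm:taut} applied to the square gives a map $\Theta:\Omega\times\Omega\to\Gamma$ which is invariant under the diagonal action of $\Lambda$ and satisfies $\Theta(\gamma_1\omega_1,\gamma_2\omega_2)=\gamma_2\Theta(\omega_1,\omega_2)\gamma_1\inv$.

The space $(\Omega\times(\Omega/\Gamma)\times\Omega)/\Lambda$ is also a coupling of $\Gamma$ with itself, the two copies acting on the first and last coordinates. With the fundamental domains coming from $X\times(\Omega/\Gamma)\times Y$ and $Y\times(\Omega/\Gamma)\times X$, its cocycles are given by \eqref{eq:square}, so it is tame. The two maps which send $(\omega_1,\omega_0,\omega_2)$ to
$$\Theta(\omega_1,\omega_2)\qquad\text{and}\qquad\Theta(\omega_0,\omega_2)\,\Theta(\omega_0,\omega_1)\inv$$
are well defined on it and equivariant. By the uniqueness part of Theorem \ref{thm:taut}, they coincide.

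By Fubini's theorem, we can choose $\omega_0$ so that $\Phi=\Theta(\omega_0,\cdot)$ satisfies $\Phi(\gamma\omega)=\gamma\Phi(\omega)$ and $\Theta(\omega_1,\omega_2)=\Phi(\omega_2)\Phi(\omega_1)\inv$ almost everywhere. The $\Lambda$-invariance of $\Theta$ then says that $\Phi(\lambda\omega)\inv\Phi(\omega)$ is almost everywhere equal to a constant $\rho(\lambda)$. Clearly $\rho$ is a homomorphism.

The set $D=\Phi\inv(1)$ is a fundamental domain for $\Gamma$, so $m(D)=m(Y)$. It is invariant under $\ker\rho$, which has a fundamental domain in $\Omega$. As $0<m(D)<+\infty$, the group $\ker\rho$ is finite. Finally, we get a fundamental domain for $\Lambda$ by choosing a representative $\gamma$ of each coset in $\Gamma/\rho(\Lambda)$, and a fundamental domain for $\ker\rho$ in each of the corresponding sets $\gamma D$. This proves \eqref{eq:index}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
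Choose a gauge by Lemma \ref{lem:gauge} and a large group $B$ by Lemma \ref{lem:large}, and let $\Gamma=\Gamma(B)$. These lemmas also give the last two assertions of the theorem, since $\Gamma$ contains $B$ and is solvable when $B$ is. The proof of Lemma \ref{lem:gauge} shows that Proposition \ref{prop:furman} applies to every $\varphi$-integrable coupling of $\Gamma$. Item (2) follows, as \eqref{eq:index} shows that $\rho(\Lambda)$ has finite index.

To prove (3), let $\Omega$ be the coupling associated with the orbit equivalence, so that the two given actions are $\Gamma\curvearrowright\Omega/\Lambda$ and $\Lambda\curvearrowright\Omega/\Gamma$. Identify $\Omega/\Gamma$ with $D=\Phi\inv(1)$. Then $\lambda\in\Lambda$ acts on $D$ as $(\rho(\lambda),\lambda)$. The map $\Phi$ descends to a $\Gamma$-equivariant map $\Omega/\Lambda\to\Gamma/\rho(\Lambda)$, and the fiber over the trivial coset is $\rho(\Lambda)$-equivariantly isomorphic to $D/\ker\rho$. This is the first assertion of (3).

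By \eqref{eq:index} we have $[\Gamma:\rho(\Lambda)]=\abs{\ker\rho}$. If $\Lambda$ has no non-trivial finite normal subgroup, the right-hand side equals $1$. If $\rho(\Lambda)$ is ergodic on $\Omega/\Lambda$, the left-hand side equals $1$. In both cases $\rho$ is an isomorphism, and the actions are conjugate through $\rho$.

For (1), the coupling is tame, so Theorem \ref{thm:taut} applies to it directly. The inverse of the map it provides satisfies the conclusion of Proposition \ref{prop:furman} with $\rho=\mathrm{id}$. The argument just given shows that the two actions are conjugate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:L1}]
Take the solvable group given by Theorem \ref{thm:main} for $\varphi(t)=\log(1+t)$. It contains $A\rtimes A^\times$, so it has exponential growth. The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear.

By Le Ma\^itre's reconstruction theorem \cite[Sec. 3.3]{LM}, every abstract isomorphism between the $\LL^1$ full groups of two ergodic actions is the conjugation by a measure-preserving transformation. So under (3) we may assume that the two $\LL^1$ full groups are equal. Each action then takes values in the $\LL^1$ full group of the other, which gives (4) with $p=1$. Finally, an $\LL^p$ cocycle is $\varphi$-integrable, so (4) implies (1) by Theorem \ref{thm:main}(1).
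\end{proof}

\section{Further remarks and questions}\label{sec:further}

\subsection{Optimality}\label{sec:optimal}

An infinite finitely generated amenable group has non-conjugate free ergodic actions, for instance Bernoulli shifts with different entropies. They are orbit equivalent by \cite{OW}. Moreover, any orbit equivalence between actions of finitely generated groups is $\varphi$-integrable for some sufficiently slow unbounded concave $\varphi$, since this is a condition on finitely many almost everywhere finite functions. So the group in Theorem \ref{thm:main} has to depend on $\varphi$.

The induced actions in Theorem \ref{thm:main}(3) do occur. If $\Gamma_0\leq\Gamma$ has index $k$ and acts freely on $X_0$, then the induced $\Gamma$-action is orbit equivalent, with bounded cocycles, to the product action of $\Gamma_0\times\Z/k\Z$ on $X_0\times\Z/k\Z$.

\subsection{Quasi-isometries}

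Amenability is a quasi-isometry invariant, and Shalom \cite{Sha} proved that quasi-isometric amenable groups admit a coupling whose cocycles are bounded. Theorem \ref{thm:main}(2) thus has the following consequence.

\begin{cor}
Let $\Gamma$ be as in Theorem \ref{thm:main}. Every finitely generated group quasi-isometric to $\Gamma$ maps with finite kernel onto a finite index subgroup of $\Gamma$.\qed
\end{cor}

\subsection{Questions}

Belinskaya's theorem only requires one of the two cocycles to be integrable. We used the second cocycle in order to invert $\Phi_\omega$.

\begin{qu}
Does Theorem \ref{thm:main}(1) remain true when only one cocycle is assumed to be $\varphi$-integrable?
\end{qu}

Kerr and Li \cite{KL} study Shannon orbit equivalence, where the cocycle partitions are only required to have finite entropy. This gives no control on word lengths, so Proposition \ref{prop:gap} does not apply.

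\begin{qu}
Is there an infinite finitely generated amenable group whose Shannon orbit equivalent free actions are always conjugate?
\end{qu}

Finally, the derived groups of topological full groups of minimal subshifts motivated the introduction of $\LL^1$ full groups. They are finitely generated, simple and amenable, and they contain many commuting subgroups. Since they have no proper finite index subgroups, superrigidity for them would hold without any exception.

\begin{qu}
Can such a group satisfy the conclusions of Theorem \ref{thm:main} for $\varphi(t)=t$? Can a finitely presented amenable group satisfy them for $\varphi(t)=\log(1+t)$?
\end{qu}

\end{document}
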